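# REGULARITY OF ALMOST MINIMAL SETS NEAR SIMPLEX CONES, IN ALL DIMENSIONS

Claude

*Autonomous unpublished manuscript*

**Résumé.** Nous démontrons qu'un ensemble presque minimal de codimension 1 dans $\mathbb R^n$, $n\ge4$, assez proche d'un cône simplicial régulier, est localement l'image de ce cône par un difféomorphisme de classe $C^{1,\beta}$.

**Abstract.** We prove that an almost minimal set of codimension 1 in $\mathbb R^n$, $n\ge 4$, which is close enough to a regular simplex cone, is locally the image of this cone by a $C^{1,\beta}$ diffeomorphism. We assume no separation property, no bound on the mean curvature, and no point of high density. Plateau's laws follow for all such sets, outside a closed set of dimension at most $n-4$.

**AMS classification.** 49Q20, 49Q05.

**Key words.** Almost minimal sets, Simplex cones, Plateau's laws, Paired calibrations.

### CONTENTS

PART I : INTRODUCTION AND DEFINITIONS
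- 1\. Introduction
- 2\. Frames, labels, and the excess

PART II : SEPARATION, AND THE LINEARIZED PROBLEM
- 3\. There is no passage between two chambers
- 4\. Jacobi fields on a simplex cone

PART III : DECAY OF THE EXCESS
- 5\. Where the labels are, and two flux estimates
- 6\. A Caccioppoli inequality
- 7\. The blow-up argument

PART IV : PARAMETERIZATIONS
- 8\. We glue local descriptions
- 9\. Proof of the main results, and what is left open

### FREQUENTLY USED NOTATION

- $d=n-1$, $B_r=B(0,r)$, and $t_+=\max(t,0)$.
- Integrals on $d$-dimensional sets are taken against $\mathcal H^d$.
- $C$ and $c$ are positive constants that depend only on $n$ and $\alpha$.
- $h_{ij}$, $\nu_{ij}$, $\Omega_i$, $F_{ij}$, $X$, $S$ are attached to a frame $\ell$; see near (2.4).
- $A_i$, $\Sigma_{ij}$, $\Sigma_*$, $\delta$ are attached to a labelled set; see near (2.5).
- $\mu$, $V$, $\mathcal E$ are the tilt, the height, and the excess; see (2.6)-(2.8).

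## PART I : INTRODUCTION AND DEFINITIONS

### 1. Introduction

The goal of this paper is to extend J. Taylor's description of the singularities of soap films to all dimensions, near the cones that come from regular simplices. We fix $n\ge4$ and $\alpha\in(0,1]$.

**Definition 1.1.** *Let $U\subset\mathbb R^n$ be open and $a\ge0$. We denote by $AM(U,a)$ the class of relatively closed sets $E\subset U$ of locally finite $\mathcal H^d$-measure, which are coral (that is, equal to the support of $\mathcal H^d_{|E}$), and such that*
$$\mathcal H^d(E\cap B)\le \mathcal H^d(\varphi(E\cap B))+a r^{d+\alpha}\tag{1.2}$$
*whenever $B\subset U$ is a closed ball of radius $r$ and $\varphi:E\to\mathbb R^n$ is Lipschitz, with $\varphi(x)=x$ on $E\setminus B$ and $\varphi(E\cap B)\subset B$. When $a=0$, we say that $E$ is minimal.*

Locally these are the almost minimal sets of [D4], Definition 20.2, with no boundary piece and the gauge function $ar^\alpha$. They include Almgren's $(\mathbf M,Cr^\alpha,\delta)$-minimal sets, and hence the boundaries of minimizing clusters [A].

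Let $1\le k\le n$, and let $\ell_0,\dots,\ell_k$ be affine functions whose gradients lie at mutual distances 1. The set $X$ where $\max_i\ell_i$ is attained at least twice is called a *simplex cone of order $k$*. Its *spine* is the affine $(n-k)$-plane where all the $\ell_i$ are equal.

For $k=1,2,3$ we get a hyperplane, $\mathbb Y\times\mathbb R^{n-2}$, and $\mathbb T\times\mathbb R^{n-3}$. For $k=n$ we get the cone over the $(n-2)$-skeleton of a regular $n$-simplex. All these cones are minimal, by Lawlor and Morgan [LM].

**Theorem 1.3.** *There is $\beta=\beta(n,\alpha)>0$ such that for each $\tau>0$ we can find $\varepsilon>0$ with the following property. Let $X$ be a simplex cone, of any order, whose spine contains $0$, and let $E\in AM(B_1,\varepsilon)$. Suppose that each point of $E$ is within $\varepsilon$ of $X$, and that each point of $X\cap B_1$ is within $\varepsilon$ of $E$. Set $B=B(0,10^{-3})$. Then there is a $C^{1,\beta}$ diffeomorphism $\Phi:B\to\Phi(B)$ such that*
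$$\|\Phi-\mathrm{id}\|_{C^{1,\beta}(B)}\le\tau\quad\text{and}\quad E\cap\Phi(B)=\Phi(X\cap B).$$
*For $x\in X\cap B$, $E$ has a unique blow-up limit at $\Phi(x)$, which is isometric to the blow-up limit of $X$ at $x$.*

**Corollary 1.4.** *For each $E\in AM(U,a)$ there is a relatively closed set $Z\subset E$, of Hausdorff dimension at most $n-4$, such that near each point of $E\setminus Z$, $E$ is the image by a $C^{1,\beta}$ diffeomorphism of a hyperplane, of $\mathbb Y\times\mathbb R^{n-2}$, or of $\mathbb T\times\mathbb R^{n-3}$. When $n=4$, $Z$ is discrete.*

**Corollary 1.5.** *If $E$ is minimal in $\mathbb R^n$, and $R_m^{-1}E$ converges to a simplex cone for some sequence $R_m\to+\infty$, then $E$ is a simplex cone.*

Let us say what was known. In $\mathbb R^3$ the local description is due to Taylor [Ta], and David [D2], [D3] gave versions at a fixed scale. Near $\mathbb T$, he needed to know that $E$ contains a point of type $\mathbb T$, or that it separates. Liang [Li] showed that otherwise the singular curves of $E$ would be knotted. This question in $\mathbb R^3$ is the subject of the recent paper of Caselli and Lihn [CL], and we leave $n=3$ aside.

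In higher dimensions, the case $k=1$ goes back to Almgren [A]. For $k=2$, Simon [Si2] treated stationary varifolds, and Luu [Lu] obtained biHölder parameterizations of minimal sets in $\mathbb R^4$. The closest result to ours is due to Colombo, Edelen, and Spolaor [CES]. They treat $k=3$ for varifolds with bounded mean curvature, under a "no-holes" condition which says that there are points of high density all along the spine. They check this condition for clusters, and for minimizing sets that carry a cycle structure. White [W] announced results of this type in 1985, but as far as we know the proofs did not appear.

For $k\ge4$ we know of no proof, even for exactly minimizing partitions. The difficulty is that the no-holes condition is obtained from the list of minimal cones in $\mathbb R^k$, which is unknown when $k\ge4$. We shall not look for points of high density at all; they will come out at the end of the proof.

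We need a result from [D4]: almost minimal sets pass to the limit together with their Hausdorff measures, so a deformation designed for the limit can be tested on the sets of the sequence. We use this in Section 3 to show that $E$ separates the $k+1$ chambers of $X$. As in Lemma 7.38 of [D4], a hole would allow a radial projection that removes too much measure. This is also Liang's argument in [Li], and the knots that stop it in $\mathbb R^3$ do not exist when $n\ge4$.

Once $E$ separates, we can measure the defect in the paired calibration of [LM], and this replaces the density assumption. Our two quantities $\mu$ and $V$ are of the same type as the relative entropy and weighted volume of Fischer, Hensel, Laux, and Simon [FHLS]. We prove that they decay, by De Giorgi's blow-up scheme and an induction on $k$. The test vector field of Section 6 comes from [Si2].

Section 4 deals with the linearized problem, and Sections 5-7 with the decay. The parameterization is built in Section 8.

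### 2. Frames, labels, and the excess

We use three facts from [D4]. With no boundary piece, they go back to [A], [DS], [D1], and [D2].

First (Proposition 4.1 and Theorem 5.16), the sets $E\in AM(U,a)$ are rectifiable, and there is $a_0>0$ such that
$$C^{-1}r^d\le\mathcal H^d(E\cap B(x,r))\le Cr^d\quad\text{when } x\in E,\ B(x,2r)\subset U,\ ar^\alpha\le a_0.\tag{2.1}$$
Next (Theorems 10.8 and 10.97, and Lemma 22.3), if $E_m\in AM(U,a_m)$, $a_m\to0$, and $E_m$ converges to $E$ locally in $U$ for the Hausdorff distance, then
$$E\in AM(U,0),\text{ and }\mathcal H^d_{|E_m}\text{ converges weakly to }\mathcal H^d_{|E}\text{ in }U.\tag{2.2}$$
Finally (Theorems 28.4, 28.7, 29.1, and Corollary 29.53), the blow-up limits of $E\in AM(U,a)$ are minimal cones, and if $E$ is minimal in $\mathbb R^n$,
$$r^{-d}\mathcal H^d(E\cap B(x,r))\text{ is nondecreasing, and is constant only if $E$ is a cone centered at $x$.}\tag{2.3}$$

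Let $I$ be a set with $k+1$ elements. A *frame* of order $k$ is a family $\ell=(\ell_i)_{i\in I}$ of affine functions with $\sum_i\ell_i=0$, whose gradients $p_i$ lie at mutual distances 1. Set $h_{ij}=\ell_j-\ell_i$ and $\nu_{ij}=p_j-p_i$. Then $|p_i|\le1$, and for distinct $i,j,l$,
$$p_i\cdot\nu_{ij}=-1/2\quad\text{and}\quad p_l\cdot\nu_{ij}=0.\tag{2.4}$$

Denote by $J(z)$ the set of indices for which $\ell_i(z)$ is maximal. The chambers, faces, cone, and spine of $\ell$ are
$$\Omega_i=\{J=\{i\}\},\qquad F_{ij}=\{J\supset\{i,j\}\},\qquad X=\bigcup F_{ij},\qquad S=\{J=I\}.$$
Two frames indexed by $I$ differ by an isometry. For $z\in X$, the functions $\ell_j$, $j\in J(z)$, minus their average, form a frame which we call the *subframe* at $z$. Its spine contains $z$, and its cone coincides with $X$ near $z$. For affine functions we use the norm $\|f\|_{z,r}=r^{-1}|f(z)|+|\nabla f|$.

A *labelled set in $B(z,r)$* is a set $E\in AM(B(z,2r),a)$, with $ar^\alpha\le a_0$, together with the choice of a label $i\in I$ for each component of $B(z,r)\setminus E$. Let $A_i$ be the union of the components with label $i$.

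The $A_i$ form a Caccioppoli partition of $B(z,r)$ (see [AFP], Section 4.4). Set $\Sigma_{ij}=\partial^*A_i\cap\partial^*A_j\subset E$, and let $\Sigma_*$ be the rest of $E\cap B(z,r)$. On $\Sigma_{ij}$, let $\nu$ be the unit normal that points from $A_i$ to $A_j$. For compactly supported Lipschitz functions $\Psi$ and $e\in\mathbb R^n$,
$$\int_{A_i}\partial_e\Psi=\sum_{j\ne i}\int_{\Sigma_{ij}}\Psi\;\nu\cdot e.\tag{2.5}$$

Given a frame $\ell$, we set $\delta=\nu-\nu_{ij}$ on $\Sigma_{ij}$, and then
$$\mu=\sum_{i<j}|\delta|^2\,\mathcal H^d_{|\Sigma_{ij}}+\mathcal H^d_{|\Sigma_*},\tag{2.6}$$
$$V(W)=\sum_{i\ne l}\int_{A_i\cap W}(h_{il})_+\,dx,\tag{2.7}$$
$$\mathcal E(z,r,\ell)=r^{-d}\mu(B(z,r))+r^{-d-2}V(B(z,r))+(ar^\alpha)^{1/4}.\tag{2.8}$$
The excess $\mathcal E$ is invariant under dilations. The exponent $1/4$ is there to make $a^{1/2}$ negligible compared to $\mathcal E(0,1,\ell)$.

**Lemma 2.9.** *For any two frames indexed by $I$,*
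$$\mathcal E(z,r,\ell')\le C\mathcal E(z,r,\ell)+C\|\ell-\ell'\|_{z,r}^2,\tag{2.10}$$
*and if $z$ lies in the spine of $\ell$,*
$$\min(1,\|\ell-\ell'\|^2_{z,r})\le C\mathcal E(z,r,\ell)+C\mathcal E(z,r,\ell').\tag{2.11}$$

We may assume that $B(z,r)=B_1$. The tilt part of (2.10) follows from (2.1). For the height, notice that if $|h-h'|\le\kappa$,
$$h'_+\le 2h_++2\kappa\mathbf 1_{\{|h|\le\kappa\}},\tag{2.12}$$
and that the slab $\{|h_{il}|\le\kappa\}\cap B_1$ has volume at most $C\kappa$.

For (2.11), fix $i\neq j$ and a small cylinder $W\subset B_1$ around a disk of $F_{ij}$, on which the other $\ell_l$ are smaller than $\max(\ell_i,\ell_j)-c$. Consider a point of $W\setminus E$ where $h_{ij}h'_{ij}<0$. Whatever its label is, $\min(|h_{ij}|,|h'_{ij}|)$ is at most $C$ times the sum of the integrands of $V$ and $V'$ at this point. On the other hand, $h_{ij}$ and $h'_{ij}$ are affine with unit gradients, so
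$$\int_{W\cap\{h_{ij}h'_{ij}<0\}}\min(|h_{ij}|,|h'_{ij}|)\ge c\min(1,\|h_{ij}-h'_{ij}\|_{0,1}^2).$$
This is a direct computation when $h'_{ij}$ is close to $h_{ij}$, and follows by compactness otherwise. $\square$

**Lemma 2.13.** *Let $\ell$ be a frame whose spine contains $0$, and let the $E_m$ be labelled sets in $B_1$, with $a_m\to0$.*

*(a) If $\mathcal E_m(0,1,\ell)\to0$, then $\mathbf 1_{A_i}\to\mathbf 1_{\Omega_i}$ in $L^1(B_1)$, $\mathcal H^d_{|\Sigma_{ij}}\to\mathcal H^d_{|F_{ij}}$ weakly in $B_1$, and $E_m\to X$ locally in $B_1$.*

*(b) If $\mathbf 1_{A_i}\to\mathbf 1_{\Omega_i}$ in $L^1(B_1)$ and $E_m\to X$ locally in $B_1$, then $\mathcal E_m(0,r,\ell)\to0$ for $r<1$.*

In (a), the $L^1$ convergence follows from $V\to0$. By (2.5), and since $\mu\to0$, the measures $\sum_j\nu_{ij}\mathcal H^d_{|\Sigma_{ij}}$ converge to $\sum_j\nu_{ij}\mathcal H^d_{|F_{ij}}$. The $\nu_{ij}$, $j\ne i$, are linearly independent, so each term converges. Then $\mathcal H^d_{|E_m}\to\mathcal H^d_{|X}$, and (2.1) gives the Hausdorff convergence.

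In (b), clearly $V\to0$. For a test function $\psi\ge0$, the identity $|\delta|^2=2-2\nu\cdot\nu_{ij}$ and (2.5) yield
$$\frac12\int\psi\,d\mu\le\int_{E_m}\psi+\sum_i\int_{A_i}p_i\cdot\nabla\psi .$$
By (2.2) the right-hand side tends to the same expression for $X$ and the $\Omega_i$, which vanishes. $\square$

We want to parameterize $E$ by giving equations for it.

**Definition 2.14.** *A $C^1$ map $u=(u_i)_{i\in I}$ describes the labelled set $E$ in the open set $W$ when, for each $z\in W$:*

- *the set of indices for which $u_i(z)$ is maximal is $\{i\,;\,z\in\overline{A_i}\}$;*
- *this set has at least two elements if and only if $z\in E$;*
- *$|\nabla u_i(z)-\nabla u_j(z)|=1$ when $i\ne j$ both lie in this set.*

**Proposition 2.15.** *There are $\beta>0$ and $\varepsilon_0>0$ such that the following holds. Let $\ell$ be a frame whose spine contains $0$, and let $E$ be a labelled set in $B_1$ with $\mathcal E(0,1,\ell)\le\varepsilon_0$. Then there is a map $u$ that describes $E$ in $B_{1/100}$, with $\|u-\ell\|_{C^{1,\beta}}\le C\,\mathcal E(0,1,\ell)^{1/2}$.*

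This will be proved in Sections 5-8, by induction on the order of $\ell$.

## PART II : SEPARATION, AND THE LINEARIZED PROBLEM

### 3. There is no passage between two chambers

In this section we produce the labels.

**Lemma 3.1.** *Let $\ell$ be a frame whose spine contains $0$, and pick points $x_i\in\Omega_i\cap B_{1/2}$. Suppose that $E_m\in AM(B_1,a_m)$, $a_m\to0$, and $E_m\to X$ locally in $B_1$. Then for $m$ large the $x_i$ lie in different components of $B_{1/2}\setminus E_m$.*

Suppose instead that $x_i$ and $x_j$ lie in the same component for infinitely many $m$.

We first define a retraction on $X$. For $z\in\overline{\Omega_l}$, set
$$\pi(z)=z-t(z)p_l,\quad\text{with } t(z)=2\min_{l'\ne l}(\ell_l-\ell_{l'})(z).$$
By (2.4), $\pi(z)\in\partial\Omega_l$, and $\pi$ is a Lipschitz retraction from $\mathbb R^n$ onto $X$. Since $\pi(z)\cdot p_l=\ell_l(\pi(z))\ge0$, we also have $|\pi(z)|\le|z|$.

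Choose a small open disk $D$, centered at some point $q$, with $\overline D$ contained in the relative interior of $F_{ij}\cap B_{1/5}$. The set $\gamma_0=\pi^{-1}(q)$ is the union of the two half lines $q+\mathbb R_+p_i$ and $q+\mathbb R_+p_j$. Let $P$ be a convex polytope with $\overline{B_{1/2}}\subset\operatorname{int}P$ and $P\subset B_{0.6}$.

For $m$ large, $E_m$ misses any given compact subset of $B_1\setminus X$. So we can go in $P\setminus E_m$ from one endpoint of $\gamma_0\cap P$ to $x_i$, then to $x_j$, then to the other endpoint. This gives a simple polygonal arc $\gamma\subset P\setminus E_m$, with the same endpoints as $\gamma_0\cap P$, and otherwise interior to $P$.

Because $n\ge4$, the ball pairs $(P,\gamma)$ and $(P,\gamma_0\cap P)$ are unknotted ([RS], Theorem 7.1). Each is thus piecewise linearly homeomorphic, relative to $\partial P$, to the cone over their common boundary. We get a piecewise linear homeomorphism $\Theta$ of $\mathbb R^n$ which is the identity outside $P$ and sends $\gamma$ to $\gamma_0\cap P$.

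For $m$ large, the compact set $\pi(\Theta(E_m\cap\overline{B_{0.9}}))$ does not contain $q$. Let $\Lambda:X\setminus\{q\}\to X\setminus D$ be the radial projection from $q$ to $\partial D$ on $D$, and the identity elsewhere.

Take $s>0$ small, and a cut-off function $\chi$ with values in $[0,1]$, equal to 1 on $B_{0.7}$ and to 0 outside $B_{0.7+s}$, with $|\nabla\chi|\le2/s$. The map
$$\varphi(z)=z+\chi(z)\big(\Lambda(\pi(\Theta(z)))-z\big)$$
is Lipschitz on $E_m$, and admissible in (1.2) with $B=\overline{B_{0.7+s}}$. It sends $E_m\cap B_{0.7}$ into $X\cap B_{0.7}\setminus D$.

On $E_m\cap B\setminus B_{0.7}$ we have $\Lambda\pi\Theta=\pi$, and $|\pi(z)-z|\le s$ for $m$ large. So $\varphi$ is $C$-Lipschitz there, with $C$ independent of $s$. We apply (1.2), let $m\to+\infty$, and use (2.2):
$$\mathcal H^d(X\cap B_{0.7})\le\mathcal H^d(X\cap B_{0.7})-\mathcal H^d(D)+Cs.$$
This is false for $s$ small. $\square$

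### 4. Jacobi fields on a simplex cone

Fix a frame of order $k$ whose spine contains $0$. For distinct $i,j,l$, the three faces $F_{ij},F_{jl},F_{li}$ meet along a $(d-1)$-dimensional face $\Gamma_{ijl}$.

Denote by $\mathscr H(W)$ the space of families $f=(f_{ij})$, with $f_{ij}=-f_{ji}\in H^1(F_{ij}\cap W)$, whose traces satisfy
$$f_{ij}+f_{jl}+f_{li}=0\quad\text{on }\Gamma_{ijl}.\tag{4.1}$$
Integrals on $X$ are sums over the faces. We say that $f\in\mathscr H(W)$ is a *Jacobi field* if $\int_X\nabla f\cdot\nabla\psi=0$ for every $\psi\in\mathscr H(W)$ with compact support. We say that $f$ is *rigid* if $f_{ij}(z)=\nu_{ij}\cdot(b+Mz)$, with $b\in\mathbb R^n$ and $M$ skew-symmetric.

**Proposition 4.2.** *There is $\gamma=\gamma(n)\in(0,1]$ such that for each Jacobi field $f$ in $B_1$, we can find a rigid field $g$ with $\int_{X\cap B_1}g^2\le\int_{X\cap B_1}f^2$ and*
$$\int_{X\cap B_r}(f-g)^2\le r^{d+2+2\gamma}\int_{X\cap B_1}f^2\quad\text{for }0<r<1.$$

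We start with local remarks. Set $X'=\{z\,;\,J(z)\text{ has at least 4 elements}\}$, which has codimension at least 2 in the faces. Near a point of $\Gamma_{ijl}\setminus X'$, we identify the three faces with a half space $\{s\ge0\}$. We write $f^1,f^2,f^3$ for $f_{ij},f_{jl},f_{li}$, and $\bar f$ for their average.

If $f$ is a Jacobi field, $\bar f$ is harmonic and vanishes on $\{s=0\}$. Testing with $(\psi,-\psi,0)$ and its permutations shows that the $f^a-\bar f$ are harmonic, with a Neumann condition. By odd and even reflection, $f$ is smooth up to the boundary away from $X'$, and on $\{s=0\}$,
$$\partial_sf^1=\partial_sf^2=\partial_sf^3\quad\text{and}\quad\partial_s\sum_a|\nabla f^a|^2=0.\tag{4.3}$$
Rigid fields satisfy (4.1) and the first part of (4.3), so they are Jacobi fields by Green's formula.

Set $\rho(z)=\operatorname{dist}(z,X')$. Let $\chi_t$ be equal to 0 when $\rho\le t^2$, to 1 when $\rho\ge t$, and affine in $\log\rho$ in between. Then $|\nabla\chi_t|\le2/(\rho|\log\rho|)$, and $\int|\nabla\chi_t|^2\to0$ locally on $X$ as $t\to 0$. If $X'$ is empty, take $\chi_t=1$.

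**Lemma 4.4.** *Every $\psi\in\mathscr H(B_1)$ with compact support is an $H^1$ limit of families $(Y\cdot\nu_{ij})$, with $Y\in C_c^\infty(B_1,\mathbb R^n)$.*

By Hardy's inequality in codimension 2, $\psi^2/(\rho\log\rho)^2$ is integrable near $X'$. Hence $\chi_t\psi\to\psi$ in $H^1$. With a partition of unity, we reduce to the local situation above, the case of a single face being obvious.

There $\bar\psi$ is a limit of smooth functions that vanish near $\{s=0\}$. The $\psi^a-\bar\psi$ are limits of smooth functions that add up to 0 and do not depend on $s$ near $\{s=0\}$. For the resulting families, we take $Y=\frac23\sum_a\psi^a\nu_a$ near $\Gamma_{ijl}$, where the $\nu_a$ are the three normals, and correct $Y$ in the interior of the faces. $\square$

Next we separate variables. The Dirichlet form on $X\cap\partial B_1$, restricted by (4.1), has an orthonormal basis of eigenfunctions $g_N$. We write the eigenvalues as $\lambda_N(\lambda_N+d-2)$, with $\lambda_N\ge0$ and $\lambda_N\to+\infty$. The functions $r^{\lambda_N}g_N$ are Jacobi fields.

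If $f$ is a Jacobi field in $B_1$, we test it against $\eta(r)g_N$, solve the resulting differential equation, and discard $r^{2-d-\lambda_N}$ because its energy is infinite. We get
$$f=\sum_Nc_N\,r^{\lambda_N}g_N.\tag{4.5}$$
The terms are orthogonal on each $B_r$, both in $L^2$ and for the Dirichlet form. So Proposition 4.2 follows from the first part of the next lemma.

**Lemma 4.6.** *(a) The Jacobi fields that are homogeneous of degree $\lambda\in[0,1]$ are rigid.*

*(b) For each Jacobi field in $B_1$, $\sup_{X\cap B_{1/2}}|\nabla f|^2\le C\int_{X\cap B_1}|\nabla f|^2$.*

We argue by induction on $k$; the case $k=1$ is classical.

If $\lambda=0$, the $f_{ij}$ are constants. By (4.1), $f_{ij}=c_j-c_i=b\cdot\nu_{ij}$ for some $b$, and $f$ is rigid.

Suppose now that $f_{ij}(z)=v_{ij}\cdot z$, with $v_{ij}\perp\nu_{ij}$. By (4.1), $v_{ij}+v_{jl}+v_{li}$ is orthogonal to $\Gamma_{ijl}$. Its component in the plane normal to $\Gamma_{ijl}$ vanishes too, by (4.3) and because the three conormals add up to 0. So there is a linear map $L$ on $S^\perp$ with $L\nu_{ij}=v_{ij}$. The quadratic form $x\cdot Lx$ vanishes on all the edges $\nu_{ij}$ of a simplex, hence on $S^\perp$. Thus $L$ extends to a skew-symmetric matrix, and $f$ is rigid.

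It is therefore enough, for (a), to show that if $0<\lambda\le1$, then $f$ is linear on each face.

For $e\in S$, difference quotients and the usual Caccioppoli inequality show that $\partial_ef$ is a Jacobi field, of degree $\lambda-1$. By (4.5) it vanishes if $\lambda<1$. If $\lambda=1$, it is equal to $b_e\cdot\nu_{ij}$, where $b_e\in S^\perp$ is linear in $e$. In that case we subtract a rigid field with $Me=b_e$ for $e\in S$. So we may assume that $f=|x|^\lambda g(x/|x|)$, where $x$ is the projection of $z$ on $S^\perp\simeq\mathbb R^k$.

If $k=2$, $f$ is smooth on each closed face, hence linear.

If $k=3$, $g$ lives on the six arcs of the tetrahedral net, which have length $\omega=\arccos(-1/3)$, and $g''+\lambda^2g=0$. As in [CES], we pass to the derivative. Use the orientation of the sphere to match the normals with the orientations of the arcs. Then $G=g'$ does not depend on these orientations. It is continuous at the vertices by (4.3), and its three outgoing derivatives add up to 0 by (4.1). Since $0<\lambda\omega<\pi$, $G$ is determined by its values at the four vertices, and these satisfy
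$$\sum_{w\ne v}G(w)=3\cos(\lambda\omega)\,G(v).$$
The adjacency matrix of the tetrahedron has the eigenvalues $3$ and $-1$. So either $G=0$ and $g=0$, or $\cos(\lambda\omega)=-1/3$. In this last case $\lambda=1$, and $f$ is linear on the faces.

If $k\ge4$, we use the argument of Lichnerowicz. The faces of the link in $S^\perp$ are pieces of unit spheres of dimension $q=k-2\ge2$. On these, $\Delta g=-\kappa g$ with $\kappa=\lambda(\lambda+q-1)$, and
$$\tfrac12\Delta|\nabla g|^2=|\nabla^2g|^2-(\kappa-q+1)|\nabla g|^2 .$$
We integrate this against $\chi_t^2$. The boundary terms cancel by (4.3), and we get
$$\int\chi_t^2|\nabla^2g|^2=(\kappa-q+1)\int\chi_t^2|\nabla g|^2-2\int\chi_t\,\nabla^2g(\nabla\chi_t,\nabla g).$$

The link does not meet $S$. So $\nabla g$ is bounded, by (b) for the subframes, and $\int|\nabla\chi_t|^2|\nabla g|^2\to0$. By Cauchy-Schwarz, $\nabla^2g\in L^2$ and the last term tends to 0. Similarly $\int|\nabla g|^2=\kappa\int g^2$. Hence
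$$\frac{\kappa^2}q\int g^2\le\int|\nabla^2g|^2=(\kappa-q+1)\,\kappa\int g^2.$$
If $g\ne0$, this forces $\kappa\ge q$, hence $\lambda=1$ and equality holds. Then $\nabla^2g$ is $-g$ times the metric, which means that $f$ is linear on each face. This proves (a).

By (a) and (4.5), $r^{-d}\int_{X\cap B(z_0,r)}|\nabla f|^2$ is nondecreasing when $z_0\in S$. Let $z\in X\cap B_{1/2}$ lie at distance $r>0$ from $S$, and let $z_0$ be its projection on $S$. By scaling, a finite covering, and (b) for the subframes,
$$|\nabla f(z)|^2\le Cr^{-d}\int_{X\cap B(z_0,3r/2)}|\nabla f|^2 .$$
Now (b) follows, by monotonicity if $r\le1/3$ and directly otherwise. $\square$

## PART III : DECAY OF THE EXCESS

From now on we take $\beta=\frac12\min(\gamma,\alpha/8)$. In Sections 5-8 we fix $k$, and assume that Proposition 2.15 holds for the orders smaller than $k$. There is no assumption when $k=1$.

A *good sequence* is a sequence of labelled sets $E_m$ in $B_1$ such that $\mathcal E_m(0,1,\ell)\to0$, where $\ell$ is a fixed frame of order at most $k$ whose spine contains $0$. We often omit the index $m$.

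### 5. Where the labels are, and two flux estimates

**Lemma 5.1.** *Along a good sequence, $\sup_{A_i\cap B_r}(h_{il})_+\to0$ for all $i,l$ and $r<1$. Thus if $W\subset B_1$ is compact, only the labels of $\bigcup_{z\in W}J(z)$ appear in $W$ for $m$ large.*

Otherwise, along a subsequence, we find points $z_m\in A_i$ that tend to some $z\in B_1$ with $i\notin J=J(z)$.

If $J=\{j\}$, a small ball around $z$ misses $E_m$ for $m$ large. This ball has a single label, which is $j$ by Lemma 2.13(a). This is a contradiction.

Otherwise the subframe at $z$ has an order smaller than $k$. In a small ball around $z$, replace the labels that are not in $J$ with a fixed element of $J$. By the two parts of Lemma 2.13, the excess of the new labelled set, relative to the subframe and in a slightly smaller ball, tends to 0. The induction assumption gives maps $u$ that describe it in a fixed ball around $z$, and that converge in $C^1$ to the subframe.

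We may assume that the index $j\in J$ for which $u_j(z_m)$ is maximal does not depend on $m$. Let $p$ be the gradient of the $j$-th function of the subframe. By (2.4), the $u_j-u_l$, $l\in J\setminus\{j\}$, increase in the direction of $p$. So for some small fixed $t>0$, the segment $[z_m,z_m+tp]$ misses $E_m$, and its initial label is $i$ all along. But its end tends to $z+tp\in\Omega_j$, and we are back to the first case. $\square$

When $\ell$ has order at least 2, set
$$s_{il}=\min_{j\ne i,l}\Big(\frac{\ell_i+\ell_l}2-\ell_j\Big).$$
On the hyperplane $\{h_{il}=0\}$, the face $F_{il}$ is the set where $s_{il}\ge0$.

**Lemma 5.2.** *Along a good sequence, for $r<1$ and $i\neq l$,*
$$\sum_j\int_{\Sigma_{ij}\cap B_r}(h_{il})_+^2\le C_rV(B_1)+o(1)\,\mu(B_1).\tag{5.3}$$
*If the order is at least 2, then for $\rho>0$ and $m$ large,*
$$\int_{A_i\cap B_{1/2}\cap\{s_{il}<\rho\}}(h_{il})_+\le C\rho\,\big(V(B_1)+\mu(B_1)\big).\tag{5.4}$$

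Set $w=(h_{il})_+$. For (5.3), apply (2.5) with $e=-p_i$ and $\Psi=\chi w^2$, where $\chi$ is a cut-off function equal to 1 on $B_r$. The left-hand side of (2.5) is at most $C_rV(B_1)$. On $\Sigma_{ij}$, (2.4) yields $\nu\cdot e\ge\frac12-|\delta|\ge\frac14-|\delta|^2$. Since $w\to0$ uniformly on $\Sigma_{ij}\cap\operatorname{spt}\chi$, by Lemma 5.1, we get (5.3).

For (5.4) we take $e=p_i+p_l$. By (2.4), $\partial_ew=0$, $\partial_es_{il}=1/2$, and $\nu_{ij}\cdot e\le0$ for all $j$. So $\nu\cdot e\le2|\delta|$ on $\Sigma_{ij}$. Let $\chi$ be a cut-off function between $B_{1/2}$ and $B_{3/4}$, and set $\psi=\chi\min((s_{il}+\rho)_+,2\rho)$. Then
$$0\le\psi\le2\rho\quad\text{and}\quad\partial_e\psi\ge\tfrac12\chi\mathbf 1_{\{|s_{il}|<\rho\}}-C\rho .$$
Now (2.5), with $\Psi=\psi w$, yields
$$\frac12\int_{A_i\cap\{|s_{il}|<\rho\}}\chi w\le C\rho V(B_1)+4\rho\sum_j\int_{\Sigma_{ij}\cap B_{3/4}}w|\delta|.$$
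We bound the last term by Cauchy-Schwarz and (5.3). Finally, Lemma 5.1 says that $s_{il}>-\rho$ on $A_i\cap B_{1/2}\cap\{w>0\}$ for $m$ large. $\square$

Since $h_{ij}^2=(h_{ij})_+^2+(h_{ji})_+^2$, (5.3) also controls $\int_{\Sigma_{ij}\cap B_r}h_{ij}^2$.

### 6. A Caccioppoli inequality

Let $E$ be a labelled set in $B_1$, and let $Y\in C_c^\infty(B_1,\mathbb R^n)$. We apply (1.2) to $z+tY(z)$, expand the Jacobian, and take $t=\pm a^{1/2}$ (or let $t\to0$ if $a=0$). For $a$ small, this gives
$$\Big|\int_E\operatorname{div}_EY\Big|\le C_Y\,a^{1/2}.\tag{6.1}$$

The vector field $(\operatorname{div}Y)p_i-\partial_{p_i}Y$ is divergence free, so its flux through $\partial^*A_i$ vanishes. We sum over $i$ and get that
$$\sum_{i<j}\int_{\Sigma_{ij}}\big[(\operatorname{div}Y)\,\nu\cdot\nu_{ij}-\nu\cdot\partial_{\nu_{ij}}Y\big]=0 .$$
We subtract this from the integral of $\operatorname{div}_EY=\operatorname{div}Y-\nu\cdot\partial_\nu Y$, and obtain
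$$\int_E\operatorname{div}_EY=\int_{\Sigma_*}\operatorname{div}_EY+\sum_{i<j}\int_{\Sigma_{ij}}\Big[\frac{|\delta|^2}2\operatorname{div}Y-\nu\cdot\partial_\delta Y\Big].\tag{6.2}$$
The terms of order 0 in $\delta$ have disappeared, even near the singularities, where we know nothing about the structure of $E$.

**Lemma 6.3.** *For each $\tau>0$ there is $C_\tau$ such that, along any good sequence and for $m$ large,*
$$\mu(B_{1/2})\le\tau\mu(B_1)+C_\tau\big(V(B_1)+a^{1/2}\big).\tag{6.4}$$

We argue by induction on the order $k'\le k$ of the frame.

*First suppose that $k'=1$.* Write $I=\{0,1\}$ and $z=(x,t)$, with $t=h_{01}(z)$. Let $\zeta_0$ be a cut-off function supported in $B_{3/4}$, with values in $[0,1]$. We choose it independent of $t$ for $|t|\le1/10$, and equal to 1 on $W=\{|x|\le1/2,\ |t|\le1/10\}$. Set $\zeta=\zeta_0^2$ and $\varphi(x,t)=(x,(1-\zeta)t)$.

For $m$ large, $|t|<1/10$ on $E\cap B_{3/4}$. If $(\nu',\nu_n)$ is the unit normal to $E$, the squared Jacobian of $\varphi$ on $E$ is
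$$|(1-\zeta)\nu'+t\nu_n\nabla\zeta|^2+\nu_n^2\le(1-\zeta)|\nu'|^2+4t^2|\nabla\zeta_0|^2+\nu_n^2\le1+Ct^2,$$
by convexity. Also, $\varphi(E\cap W)$ lies in the disk $D=W\cap\{t=0\}$. So (1.2) yields
$$\mathcal H^d(E\cap W)\le\mathcal H^d(D)+C\int_{E\cap B_{3/4}}t^2+a.$$

The bottom and top of $W$ have the labels 0 and 1, so $\int_{\Sigma_{01}\cap W}\nu\cdot\nu_{01}=\mathcal H^d(D)$ by (2.5). Hence $\mu(W)\le2(\mathcal H^d(E\cap W)-\mathcal H^d(D))$. The integral of $t^2$ on $\Sigma_{01}$ is controlled by (5.3). On $\Sigma_*$ it is $o(1)\mu(B_1)$, because $E_m\to X$. This proves (6.4).

*Now suppose that $k'\ge2$.* Let $P$ be the orthogonal projection on $S^\perp$, and set $x=Pz$. We use $Y=\chi x$, where $\chi\ge0$ is a cut-off function. On $\Sigma_{ij}$,
$$\nu\cdot P\delta=|P\delta|^2-\tfrac12|\delta|^2\le\tfrac12|\delta|^2\quad\text{and}\quad\nu\cdot x=h_{ij}+\delta\cdot x.$$
So the bracket in (6.2) is at least
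$$\frac{k'-1}2\,\chi|\delta|^2-2|x||\nabla\chi||\delta|^2-|\nabla\chi||\delta||h_{ij}| .$$
On $\Sigma_*$, $\operatorname{div}_EY\ge(k'-1)\chi-2|x||\nabla\chi|$. With (6.1), we get that
$$\frac12\int\chi\,d\mu\le2\int|x||\nabla\chi|\,d\mu+\sum_{i<j}\int_{\Sigma_{ij}}|\nabla\chi||\delta||h_{ij}|+C_Ya^{1/2}.$$

Let $\rho>0$ be small. Take for $\chi$ the product of a cut-off function between $B_{1/2}$ and $B_{3/4}$, and of another one between $\{|x|\le\rho\}$ and $\{|x|\le2\rho\}$. Then $|x||\nabla\chi|\le C\rho+C\mathbf 1_W$, where $W=\overline{B_{3/4}}\cap\{|x|\ge\rho\}$. By Young's inequality and (5.3), for $m$ large,
$$\mu(B_{1/2})\le C\rho\,\mu(B_1)+C\mu(W)+C_\rho\big(V(B_1)+a^{1/2}\big).\tag{6.5}$$

Cover $X\cap W$ by finitely many balls $B(z,r_z/2)$, with $z\in X\cap W$. We take $r_z$ so small that $\overline B(z,r_z)\subset B_1$, and that $J\subset J(z)$ on $\overline B(z,r_z)$. For $m$ large these balls cover $E_m\cap W$, and by Lemma 5.1 only the labels of $J(z)$ appear in $B(z,r_z)$.

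After rescaling we get good sequences for the subframes, whose orders are smaller than $k'$. We apply (6.4) to them, with $\tau$ replaced by $\rho$ divided by the number of balls. This gives
$$\mu(W)\le\rho\mu(B_1)+C_\rho\big(V(B_1)+a^{1/2}\big).$$
We conclude by (6.5), with $\rho$ small. $\square$

### 7. The blow-up argument

**Lemma 7.1.** *Consider a good sequence, with $\varepsilon_m^2=\mathcal E_m(0,1,\ell)>0$. After extracting a subsequence, we can find a Jacobi field $f$ in $B_1$, with $\int_{X\cap B_1}f^2\le2$ and the following property. Let the frames $\ell^m$ be such that $h^m_{ij}=h_{ij}-\varepsilon_mg_{ij}+o(\varepsilon_m)$ uniformly on $B_1$, with $g_{ij}$ affine, and let $V^m$ be the height relative to $\ell^m$. Then*
$$\limsup_{m\to+\infty}\varepsilon_m^{-2}V^m(B_r)\le\frac12\int_{X\cap B_r}(f-g)^2\quad\text{for }r<1/2.\tag{7.2}$$

We write $\varepsilon$ for $\varepsilon_m$, and cut the proof into four steps.

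**Step 1. The limit inside the faces.** Let $D$ be a small disk, relatively compact in the interior of $F_{ij}\cap B_1$. Consider a thin cylinder $\{x+t\nu_{ij}\,;\,x\in D,\ |t|<s\}$. For $m$ large only the labels $i$ and $j$ appear there, $i$ near the bottom and $j$ near the top. Set
$$f_m(x)=\int_0^s\mathbf 1_{A_i}\,dt-\int_{-s}^0\mathbf 1_{A_j}\,dt,\qquad G_m(x)=\int_0^st\,\mathbf 1_{A_i}\,dt+\int_{-s}^0|t|\,\mathbf 1_{A_j}\,dt .$$
Then $f_m^2\le2G_m$, and $\int_DG_m$ is at most the value of $V$ on the cylinder. For $\psi\in C^1_c(D)$ and $e\perp\nu_{ij}$, (2.5) yields
$$\int_Df_m\,\partial_e\psi=\int_{\Sigma_{ij}}\psi\;\delta\cdot e,\qquad\int_DG_m\,\partial_e\psi=\int_{\Sigma_{ij}}\psi\,t\;\delta\cdot e,\tag{7.3}$$
where we integrate on the part of $\Sigma_{ij}$ in the cylinder.

By Cauchy-Schwarz and (5.3), $f_m/\varepsilon$ and $G_m/\varepsilon^2$ are bounded in $BV(D)$. So $G_m/\varepsilon^2$ is equi-integrable. By a diagonal argument, $f_m/\varepsilon$ converges in $L^1$, on all such disks, to a function $f_{ij}$. We have $f_{ji}=-f_{ij}$ and $\int_{X\cap B_1}f^2\le2$.

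By Cauchy-Schwarz and Lemma 2.13(a), any weak limit in $B_1$ of $\varepsilon^{-1}\delta\,\mathcal H^d_{|\Sigma_{ij}}$ has an $L^2$ density with respect to $\mathcal H^d_{|F_{ij}}$. We identify it with (7.3) and the fact that $\delta\cdot\nu_{ij}=-|\delta|^2/2$. Thus $f_{ij}\in H^1(F_{ij}\cap B_1)$, and
$$\varepsilon^{-1}\delta\,\mathcal H^d_{|\Sigma_{ij}}\longrightarrow-\nabla f_{ij}\,\mathcal H^d_{|F_{ij}}\quad\text{weakly in }B_1.\tag{7.4}$$

**Step 2. The condition (4.1).** We claim that
$$\varepsilon^{-1}(\mathbf 1_{A_i}-\mathbf 1_{\Omega_i})\,dx\longrightarrow\sum_jf_{ij}\,\mathcal H^d_{|F_{ij}}\quad\text{weakly in }B_1.\tag{7.5}$$
This holds in our cylinders and away from $X$. So we only need to look at the $\rho$-neighborhood of the $\Gamma_{ijl}$. In this neighborhood, the part of $A_i\setminus\Omega_i$ where $\max_lh_{il}\le\varepsilon\rho^{-1/2}$ has volume at most $C\varepsilon\rho^{1/2}$, for $m$ large. The same is true of the rest of $A_i\setminus\Omega_i$, by Chebyshev's inequality for $V$. Since this holds for each $i$, (7.5) follows.

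For $\psi\in C_c^\infty(B_1)$, (2.5) gives
$$\sum_i\int_{A_i}p_i\wedge\nabla\psi=-\sum_{i<j}\int_{\Sigma_{ij}}\psi\;\nu_{ij}\wedge\delta,$$
and the similar sum for the $\Omega_i$ vanishes. We subtract, divide by $\varepsilon$, and use (7.4) and (7.5):
$$\sum_{i<j}\int_{F_{ij}}\nu_{ij}\wedge\nabla(\psi f_{ij})=0.$$
Now apply the divergence theorem on each face. Along $\Gamma_{ijl}$, the exterior product of the normal and the outer conormal is the same nonzero 2-vector for $F_{ij}$, $F_{jl}$, and $F_{li}$. We get (4.1), so $f\in\mathscr H(B_1)$.

**Step 3. The equation.** Since $a^{1/2}\le\varepsilon^4$, (6.1) and (6.2) yield
$$\sum_{i<j}\int_{\Sigma_{ij}}\nu_{ij}\cdot\partial_\delta Y=O(\varepsilon^2).$$
By (7.4), $\sum_{i<j}\int_{F_{ij}}\nabla f_{ij}\cdot\nabla(Y\cdot\nu_{ij})=0$. By Lemma 4.4, $f$ is a Jacobi field.

**Step 4. Proof of (7.2).** In a cylinder of Step 1, let $N(x)$ be the number of points of $\Sigma_{ij}$ above $x$. By slicing, $N$ is odd almost everywhere, and
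$$\int_D(N-1)=\int_{\Sigma_{ij}}\big(|\nu\cdot\nu_{ij}|-\nu\cdot\nu_{ij}\big)\le\mu(B_1)\to0.$$
When $N(x)=1$, the slice of $A_i$ above $x$ is $(-s,f_m(x))$, up to a null set.

Set $G'_m(x)=\int_{-s}^s\big[(h^m_{ij})_+\mathbf 1_{A_i}+(h^m_{ji})_+\mathbf 1_{A_j}\big]dt$. By what we just said, $G'_m/\varepsilon^2$ converges in measure to $\frac12(f_{ij}-g_{ij})^2$. By (2.12), $G'_m\le 2G_m+O(\varepsilon^2)$, so the convergence holds in $L^1(D)$.

By Lemma 5.1, the set $A_i\cap B_r\cap\{h_{ij}^m>0\}$ lies within $o(1)$ of $F_{ij}$. Its part where $s_{ij}\ge\rho$ is covered by finitely many cylinders, to which the above applies. By (2.12) and (5.4), the part where $s_{ij}<\rho$ contributes at most $C_g\,\rho\,\varepsilon^2$ to $V^m(B_r)$. We let $\rho\to0$ and get (7.2). $\square$

**Proposition 7.6.** *There are $\theta\in(0,1/16)$ and $\varepsilon_1>0$ such that the following holds. Let $\ell$ be a frame of order $k$ whose spine contains $0$, and let $E$ be a labelled set in $B_1$ with $\mathcal E(0,1,\ell)\le\varepsilon_1$. Then there is a frame $\ell'$ with $\|\ell'-\ell\|_{0,1}\le C\mathcal E(0,1,\ell)^{1/2}$ and*
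$$\mathcal E(z,\theta,\ell')\le\theta^{2\beta}\,\mathcal E(0,1,\ell)\quad\text{for all }z\in B_\theta.$$

If $\mathcal E(0,1,\ell)=0$ we keep $\ell$. Otherwise it is enough to find $\theta$ and $C$ such that the conclusion holds along a subsequence of any good sequence.

Let $f$ come from Lemma 7.1, and let $g_{ij}=\nu_{ij}\cdot(b+Mz)$ come from Proposition 4.2. We can take $|b|+|M|\le C$. Set $R_m(z)=e^{\varepsilon M}z+\varepsilon b$ and $\ell^m=\ell\circ R_m^{-1}$. These frames are as in Lemma 7.1, $\|\ell^m-\ell\|_{0,1}\le C\varepsilon$, and the spine of $\ell^m$ contains $z_m=\varepsilon b$.

Let $\mu^m$ be the tilt relative to $\ell^m$. For $r\le1/4$, set
$$T(r)=\limsup_m\varepsilon^{-2}r^{-d}\mu^m(B(z_m,r)),\qquad H(r)=\limsup_m\varepsilon^{-2}r^{-d-2}V^m(B(z_m,r)).$$
By (2.10), $T(1/4)\le C$. By (7.2) and Proposition 4.2, $H(r)\le Cr^{2\gamma}$.

The sets $r^{-1}R_m^{-1}(E_m)$ form a good sequence. Lemma 6.3, with $\tau=2^{-d-3}$, yields
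$$T(r/2)\le\tfrac18T(r)+CH(r).$$
Since $\gamma\le1$, we get that $T(r)\le Cr^{2\gamma}$ for dyadic $r\le1/4$.

Take $\theta$ dyadic. For $z\in B_\theta$ and $m$ large, $B(z,\theta)\subset B(z_m,4\theta)$, so
$$\mathcal E_m(z,\theta,\ell^m)\le C(\theta^{2\gamma}+\theta^{\alpha/4})\,\varepsilon^2 .$$
Here $C$ depends neither on $\theta$ nor on the sequence. By our choice of $\beta$, this is less than $\theta^{2\beta}\varepsilon^2$ if $\theta$ is small enough. $\square$

## PART IV : PARAMETERIZATIONS

### 8. We glue local descriptions

We now prove Proposition 2.15 for the order $k$. The point of Definition 2.14 is that it is convex.

**Lemma 8.1.** *Suppose that each $u^b$ describes $E$ in $W_b$, and that $\{\chi_b\}$ is a locally finite smooth partition of unity on $W$, with $\operatorname{spt}\chi_b\subset W_b$. Then $u=\sum_b\chi_bu^b$ describes $E$ in $W$.*

At a given point $z$, all the $u^b$ have the same set of maximal indices, so $u$ has it too. If $i\neq j$ lie in this set, $u^b_j-u^b_i$ vanishes at $z$. Its gradient is the unit normal to the common face of the blow-up limits of $A_i$ and $A_j$ at $z$, so it does not depend on $b$. Hence it is also the gradient of $u_j-u_i$. $\square$

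Away from the spine, we get descriptions from the induction assumption.

**Lemma 8.2.** *There is $c_1\in(0,1/100)$ such that the following holds. If the spine $S$ of $\ell$ contains $0$, $\mathcal E(0,1,\ell)$ is small enough, $|w|\le1/4$, and $\operatorname{dist}(w,S)\ge1/8$, then there is a map $u$ that describes $E$ in $B(w,c_1)$, with $\|u-\ell\|_{C^{1,\beta}}\le C\mathcal E(0,1,\ell)^{1/2}$.*

Cover the compact set of such $w$ by finitely many balls $B(z,r_z/100)$, with $z\notin S$, $\overline B(z,r_z)\subset B_1$, and $J\subset J(z)$ on $\overline B(z,r_z)$. If the excess is small enough, Lemma 5.1 says that only the labels of $J(z)$ appear in $B(z,r_z)$.

If $J(z)$ has one element, $E$ misses this ball by Lemma 2.13(a), and $u=\ell$ works. Otherwise we apply Proposition 2.15 to the subframe, whose excess in $B(z,r_z)$ is at most $C\mathcal E(0,1,\ell)$. We add back the average of the $\ell_j$, $j\in J(z)$, and we set $u_l=\ell_l$ for $l\notin J(z)$. This gives a description in $B(z,r_z/100)$, and we take for $c_1$ a Lebesgue number of the covering. $\square$

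Now let $E$ and $\ell$ be as in Proposition 2.15. Set $e=\mathcal E(0,1,\ell)^{1/2}$, and let $Q$ be the orthogonal projection on $S$.

**We first build the singular set of order $k$.** Let $y\in S\cap\overline{B_{1/2}}$. Set $z_0=y$, $\ell^0=\ell$, and $r_t=\theta^t/4$. Successive applications of Proposition 7.6 in the balls $B(z_t,r_t)$ give frames $\ell^t$ such that
$$\mathcal E(z_t,r_t,\ell^t)\le Ce^2r_t^{2\beta}\quad\text{and}\quad\|\ell^{t+1}-\ell^t\|_{z_t,r_t}\le Ce\,r_t^\beta .$$
Here $z_{t+1}$ is the point of the spine of $\ell^{t+1}$ such that $Qz_{t+1}=y$. It is well defined because the gradients stay within $Ce$ of the $p_i$. Moreover $|z_{t+1}-z_t|\le Ce\,r_t^{1+\beta}<\theta r_t$, which allows us to continue.

The $z_t$ converge to a point $z(y)$, and the $\ell^t$ to a frame $\ell^y$ whose spine contains $z(y)$. By (2.10),
$$\|\ell^y-\ell\|_{0,1}\le Ce\quad\text{and}\quad\mathcal E(z(y),r,\ell^y)\le Ce^2r^{2\beta}\ \text{ for }r\le1/8.\tag{8.3}$$

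For $y\ne y'$ and $r=|z(y)-z(y')|$, we claim that
$$\|\ell^y-\ell^{y'}\|_{z(y),r}\le Ce\,r^\beta.\tag{8.4}$$
When $r\le1/16$, this follows from (2.11) and (8.3), because $B(z(y),r)\subset B(z(y'),2r)$. Otherwise the first part of (8.3) is enough.

Since $\ell^y(z(y))=\ell^{y'}(z(y'))=0$, (8.4) shows that the component of $z(y)-z(y')$ in $S^\perp$ is at most $Cer$. So $y\mapsto z(y)$ is 2-Lipschitz.

**Then we glue.** For $w\in B_{1/100}$, set $\rho(w)=|w-z(Qw)|$, which is a Lipschitz function of $w$. If $\rho=\rho(w)>0$, then $w$ lies at distance at least $\rho/2$ from the spine of $\ell^{Qw}$. We apply Lemma 8.2 in $B(z(Qw),4\rho)$, and use (8.3). This gives a map $u^w$ that describes $E$ in $B(w,4c_1\rho)$, and such that $v=u^w-\ell^{Qw}$ satisfies
$$|v|\le Ce\rho^{1+\beta},\qquad|\nabla v|\le Ce\rho^\beta,\qquad[\nabla v]_{C^{0,\beta}}\le Ce.\tag{8.5}$$

Take a Whitney partition of unity $\{\chi_b\}$ on $B_{1/100}\cap\{\rho>0\}$, subordinate to balls $B(w_b,c_1\rho(w_b))$ with bounded overlap. Set $u=\sum_b\chi_bu^{w_b}$ on this set, and $u=0$ where $\rho=0$. By (8.4), the frames attached to neighboring balls differ by affine functions that satisfy (8.5). Hence $u-\ell^{Qw}$ satisfies (8.5) on $B(w,c\rho(w))$.

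With (8.4), this shows that $u$ is differentiable at each $z(y)$, with the same gradient as $\ell^y$, and that $\nabla u$ is continuous there. Let us estimate $\nabla u(w)-\nabla u(w')$. When $|w-w'|\le c\rho(w)$, we use (8.5). Otherwise $\rho(w)+\rho(w')\le C|w-w'|$, and we go through $\nabla\ell^{Qw}$ and $\nabla\ell^{Qw'}$, using (8.4) and (8.5). In both cases we get at most $Ce|w-w'|^\beta$. With (8.3), we conclude that $\|u-\ell\|_{C^{1,\beta}}\le Ce$.

By Lemma 8.1, $u$ describes $E$ where $\rho>0$. At $z(y)$ all the indices are maximal, and the gradients are those of a frame. By (8.3) and Lemma 2.13(a), $z(y)$ lies in every $\overline{A_i}$, and hence in $E$. So $u$ describes $E$ in $B_{1/100}$. This completes the induction, and the proof of Proposition 2.15. $\square$

### 9. Proof of the main results, and what is left open

**Proof of Theorem 1.3.** Suppose that the theorem fails for some $\tau$. After isometries and a dilation by 4, we get a fixed frame $\ell$, and counterexamples $E_m\in AM(B_4,a_m)$, with $a_m\to0$, that converge locally to $X$.

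By Lemma 3.1, for $m$ large we can label the components of $B_2\setminus E_m$ so that a fixed point of $\Omega_i\cap B_2$ has the label $i$. Since $\Omega_i\cap B_2$ is convex, each of its compact subsets eventually has the label $i$. By Lemma 2.13(b), $\mathcal E_m(0,1,\ell)\to0$. Proposition 2.15 gives descriptions $u$ of $E_m$ in $B_{1/100}$, with $\|u-\ell\|_{C^{1,\beta}}\to0$.

Let $L:\mathbb R^I\to S^\perp$ be the linear map such that $\ell(Lv)$ is $v$ minus the average of its coordinates. Set $\Psi(z)=z+L(u(z)-\ell(z))$. Then $\ell(\Psi(z))$ and $u(z)$ have the same maximal indices, so $E_m\cap B_{1/100}=\Psi^{-1}(X)$.

For $m$ large, $\Psi$ is a diffeomorphism whose image contains $B_{1/200}$, and $\Psi^{-1}$ is as close to the identity in $C^{1,\beta}$ as we want. The statement on blow-up limits follows from the last condition in Definition 2.14. So $\Phi=\Psi^{-1}$, dilated back, satisfies the conclusion. This is a contradiction. $\square$

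**Proof of Corollary 1.4.** Let $Z(E)$ be the set of points of $E$ where no blow-up limit is a simplex cone of order at most 3. By Theorem 1.3, $Z(E)$ is relatively closed, and $E$ has the announced description near the other points.

Theorem 1.3 also shows that $Z$ persists in the limit. That is, suppose that $E_m\to E$ as in (2.2), and that $x_m\in Z(E_m)$ tends to $x\in U$. Then $x\in Z(E)$. Otherwise $E$, and then $E_m$, would be close to a simplex cone of order at most 3 in a small ball centered at $x$, and $Z(E_m)$ would miss a fixed neighborhood of $x$.

A minimal cone that is invariant under translations in $d-2$ directions is the product of $\mathbb R^{d-2}$ and a minimal cone of $\mathbb R^3$ ([D2], Section 8). By [Ta] it is a simplex cone of order at most 3, so its set $Z$ is empty.

Together with (2.2) and the fact that blow-up limits are minimal cones, these are the assumptions of Federer's dimension reduction ([Si1], Appendix A). It yields $\dim Z(E)\le d-3=n-4$, and that $Z(E)$ is discrete when $n=4$. $\square$

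**Proof of Corollary 1.5.** Let $X$ be the limit cone; by (2.2) and (2.3) its spine contains $0$. By (2.2), the density of $E$ at infinity is the density of $X$ at the origin. Theorem 1.3, applied to $R_m^{-1}E$ for one large $m$, gives a point $x\in E$ where the blow-up limit of $E$ is isometric to $X$. By (2.3), $E$ is a cone centered at $x$, so it is a translate of this blow-up limit. $\square$

Let us end with the limits of the method. We used the codimension 1 in an essential way, since the excess is defined through a partition, and we do not know whether Theorem 1.3 holds in higher codimensions.

We also say nothing about the minimal cones that are not simplex cones, such as the cone over the 2-skeleton of the hypercube in $\mathbb R^4$. The points where they appear lie in the set $Z$ of Corollary 1.4.

Finally, it is natural to look for a version with the sliding boundary conditions of [D4], for half simplex cones that meet a smooth wall orthogonally. The compactness results that we used are available there, but the labels and the linearized problem would have to be adapted.
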